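\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbb E}
\newcommand{\fr}{\mathfrak}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\cond}{cond}

\begin{document}
\title{Cuspidal cohomology of Bianchi groups at split primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every Bianchi group there are infinitely many split primes $\mathcal P$ at which $\Gamma_0(\mathcal P)$ acquires new cuspidal cohomology. The classes come from elliptic curves: we show that every imaginary quadratic field carries infinitely many elliptic curves whose conductor is a split prime. The main step is an estimate for bilinear forms over pairs of vectors whose determinant is a cube.
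\end{abstract}
\maketitle

\section{Introduction}

Let $K=\mathbb Q(\sqrt{-d})$ with $d>0$ square-free, let $\OO$ be its ring of integers, and put $\Gamma_d=\PSL(2,\OO)$. For $\Gamma<\Gamma_d$ of finite index, let $r(\Gamma)$ be the dimension of its cuspidal cohomology, that is, of the space of homomorphisms $\Gamma\to\mathbb Q$ that kill every parabolic element. A \emph{degree one prime} is a prime $\mathcal P\subset\OO$ above a split rational prime. We write $\Gamma_0(\mathcal P)$ for the subgroup of $\Gamma_d$ that is upper triangular modulo $\mathcal P$, and $r(\mathcal P)=r(\Gamma_0(\mathcal P))$.

This paper is concerned with the non-vanishing of $r(\mathcal P)$. At inert primes, cuspidal classes can be built from base change or from totally geodesic surfaces. At degree one primes they have been found only by computation, and Jung and Reid \cite[\S2.4]{JR} record as open the question of whether they occur infinitely often. The classes inherited from $\Gamma_d$ account for $2r(\Gamma_d)$ dimensions, so the following answers the question for all $d$.

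\begin{theorem}\label{main}
For every $d$ there are infinitely many degree one primes $\mathcal P$ with
\[ r(\mathcal P)>2r(\Gamma_d). \]
Along a sequence $x\to\infty$, at least $x^{2/3-o(1)}$ of them have norm at most $x$.
\end{theorem}

We deduce this from the modularity theorem of Caraiani and Newton \cite{CN}, applied to the curves constructed for the next result.

\begin{theorem}\label{main2}
For every imaginary quadratic field $K$, infinitely many degree one primes are conductors of elliptic curves over $K$.
\end{theorem}

Put $k=1$ if $d\ne3$ and $k=-1$ if $d=3$. Up to sign, the discriminants of our curves are values of
\[ f(u,s)=64s^6+27ku^2 . \]

\begin{theorem}\label{main3}
Along a sequence $x\to\infty$, at least $x^{2/3-o(1)}$ degree one primes of norm at most $x$ are generated by some $f(u,s)$ with $u\in1+4\OO$ and $s\in1+12\OO$.
\end{theorem}

For the Picard group, Theorem \ref{main} shows that the absence of closed embedded totally geodesic surfaces proved in \cite{JR} is, infinitely often, not explained by homology.

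\begin{corollary}\label{picard}
For infinitely many degree one primes $\mathcal P\subset\mathbb Z[i]$, the principal congruence manifold $\mathbb H^3/\Gamma_1(\mathcal P)$ contains a closed embedded non-separating surface, but no closed embedded totally geodesic surface.
\end{corollary}

\section{Context and method}

\subsection{Prime level}
By Vogtmann \cite{Vo}, $r(\Gamma_d)=0$ for exactly fourteen values of $d$, among them $d=1,2,3$. Tables of $r(\mathcal P)$ go back to Grunewald, Helling and Mennicke \cite{GHM} and Cremona \cite{Cr}, and were greatly extended in \cite{FGT,Sen}. Most entries are zero. Finis, Grunewald and Tirao \cite{FGT} observe that functoriality gives no lower bound here, and ask whether $\sum_{\Nm\mathcal P\le x}r(\mathcal P)\sim Cx^{5/6}/\log x$ when $d=1$. Theorem \ref{main} gives a power lower bound along a sequence. It does not reach the exponent $5/6$, and we do not address the companion question of whether $r(\mathcal P)=0$ infinitely often.

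\subsection{Sparse polynomials}
Friedlander and Iwaniec proved that $a^2+b^4$ is prime infinitely often \cite{FI1}. They treated $a^2+b^6$ assuming the existence of exceptional characters, and noted the application to elliptic curves \cite{FI2}. Merikoski \cite{M2} treated $ax^2+by^3$ under a conjecture on Hecke eigenvalues. In \cite{M1} he considered $a^2+b^6$ over $\mathbb Z[\zeta_3]$ and proved the equidistribution of a cubic spin that arises there, but explained that the sequence is too sparse for the argument of \cite{FI1}.

\subsection{Outline}
We use only those $s$ that are products of primes of prescribed sizes. The bilinear forms of the sieve become sums over vectors $w,z\in\OO^2$ with $\det(w,z)=s^3$. We write $s=c\ell$ and apply Cauchy's inequality as in \cite{FI1}, keeping $c$ outside as one does in the dispersion method \cite{BFI}. This leads to a congruence $\ell_1^3\equiv\omega\ell_2^3$ whose modulus slightly exceeds the number of pairs $(\ell_1,\ell_2)$, so the error term cannot be bounded in absolute value.

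The new step is Proposition \ref{key}. A second use of Cauchy's inequality, with one prime factor of $c$ inside, produces triangles of vectors. A triangle is essentially determined by its three determinants, and from this we show that only multiplicative characters of $\omega$ can contribute. Those that occur are close to cubic, and are treated by cubic reciprocity. The use of an auxiliary prime recalls \cite{BSZ}, and the triangles are estimated with Gowers's box norm. Operators defined by determinants of primitive vectors also appear in recent work on shifted primes, for example \cite{JLL}.

\section{Preparation}

\subsection{Conventions}
Put $F=K(\theta)$ with $\theta^2=-3k$. This is a quadratic extension of $K$, unramified outside $6$, that contains $\zeta_3$. Let $\sigma$ generate its Galois group. We embed $K$ in $\mathbb C$ and $F$ in $\mathbb C^2$. We write $\Nm$ for the absolute norm, $\tau$ and $\varphi$ for the divisor and Euler functions, and $\E$ for an average. Functions $G$ on $(\OO/a)^\times$ are extended by zero to $\OO/a$. We put $\hat G(\chi)=\E\, G\bar\chi$ and $\|G\|_2^2=\E|G|^2$, the averages being over $(\OO/a)^\times$. The norm of the conductor of $\chi$ is $\cond\chi$.

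Implied constants may depend on $d$ and on a small constant $\varepsilon>0$ chosen in \S\ref{sieve}. So may the positive constant $\kappa$, whose value can change from line to line. For large $X$ put
\[ Z=\exp((\log X)^{1/10}),\qquad W=\exp((\log X)^{1/4}). \]
We write $U\lessapprox V$ for $|U|\le Z^{o(1)}V$, and call a quantity \emph{negligible} if it is $O_A(Z^{-A})$ for every $A$.

To \emph{separate variables} in a smooth weight is to expand it in additive characters by Fourier inversion. Suppose the rescaled variables lie in a fixed compact set and the $j$th derivatives are $O_j(Y^{O(j+1)})$. Then the Fourier transform has a majorant depending only on $Y$, of mass $Y^{O(1)}$, that decays rapidly beyond frequency $Y^{O(1)}$.

We often use $\sum_{\Nm a\le J}\tau(a)^A\ll J(\log J)^{O_A(1)}$, and the fact that $O(J/Y)$ of these $a$ have powerful part of norm exceeding $Y^2$. We also use the large sieve for primitive characters \cite{Hu}:
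\begin{equation}\label{LS}
\sum_{\cond\psi\le Q}\Big|\sum_{\Nm\ell\le L}v_\ell\psi(\ell)\Big|^2\ll(L+Q^2)\sum|v_\ell|^2 .
\end{equation}

\subsection{The choice of $X$ and of $s$}

\begin{lemma}\label{scale}
There are arbitrarily large $X$, with $X=Z^{6n}$ for an integer $n$, such that $\sum_{\Nm\fr p\le x}\psi(\fr p)\ll x/W$ whenever $X^{1/10}\le x\le X$ and $\psi$ is a unitary Hecke character of $F$ of analytic conductor at most $W$, not of the form $\Nm^{it}$.
\end{lemma}
\begin{proof}
By the Landau--Page theorem, the real primitive characters of conductor at most $Q$ have between them at most one zero in $(1-c/\log Q,1)$. If this zero exceeds $1-c/(2\log Q)$, increase $Q$ until the two are equal. So for arbitrarily large $Q$ no real zero exceeds $1-c/(2\log Q)$. Take $\log X\sim(\log Q)^2$ and apply \cite[Theorems 5.13 and 5.35]{IK}.
\end{proof}

From now on $X$ is such a number. Put $\eta=\varepsilon/100$ and $h=\lfloor\log\log X\rfloor$. We write $n=n_1+\dots+n_I$ so that
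\begin{itemize}
\item $I\ll\log\log X$, $h\le n_j\le\eta n$ for all $j$, and $n_1\ge\eta n/4$;
\item every integer in $[\varepsilon n,(1-\varepsilon)n]$ is a subsum of $n_2+\dots+n_I$.
\end{itemize}
To do this, take $h,h+1,\dots,2h-1$, then $h,2h,4h,\dots,2^ih$ where $\eta n/4<2^ih\le\eta n/2$, and then further copies of $2^ih$ until the remainder $n_1$ lies in $[2^ih,2^{i+1}h)$.

By the prime ideal theorem there are disjoint sets $\mathcal L_j$ of prime elements $\lambda\in1+12\OO$ with
\[ Z^{n_j}\le\Nm\lambda\le(1+1/I)Z^{n_j},\qquad |\mathcal L_j|\gg Z^{n_j}/(I^2\log X). \]
Let $\mathcal S=\mathcal L_1\cdots\mathcal L_I$. Its elements have norm between $X^{1/6}$ and $3X^{1/6}$, and $|\mathcal S|\gtrapprox X^{1/6}$. Note that $1/|\mathcal L_j|$ is negligible.

\subsection{Lattices}
Let $\Lambda\subset\mathbb C^2$ be a free $\OO$-lattice, with the determinant rescaled to a form $[\ ,\ ]$ such that $[\Lambda,\Lambda]=\OO$. Let $\Lambda^*$ be the set of unimodular vectors, meaning those that belong to a basis. For $z,y\in\Lambda^*$ with $a=[z,y]\neq0$, define
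\[ \omega(z,y)\in(\OO/a)^\times\quad\text{by}\quad z\equiv\omega(z,y)\,y\pmod{a\Lambda}. \]
Given $z$ and $a$, the vector $y$ is determined modulo $\OO z$. So it has $O(1)$ values with $|y|\ll|z|$. We put $\mathcal U=(\OO^2)^*$. A \emph{sequence of size $N$} is a function on $\mathcal U$, bounded by $1$ and supported where $|z|\asymp N^{1/4}$.

\begin{lemma}\label{count}
Let $\Lambda'\subset\Lambda$ be a submodule of finite index, and $\mathcal B$ a convex body stable under scalars of modulus one. Then $|\Lambda^*\cap\Lambda'\cap\mathcal B|\ll1+\mathrm{vol}(\mathcal B)/\mathrm{covol}(\Lambda')$.
\end{lemma}
\begin{proof}
If the vectors counted are all proportional, they differ by units. Otherwise a bounded dilate of $\mathcal B$ contains four $\mathbb R$-independent points of $\Lambda'$, and the volume bound applies.
\end{proof}

Let $q$ be the cube of a product of primes taken from distinct $\mathcal L_j$. The \emph{lattices of level $q$} are the modules $\OO z+q\OO^2$ with $z\in\mathcal U$. They correspond to the $\iota(q)\asymp\Nm q$ points of $\mathbb P^1(\OO/q)$, and they are free, with $[\ ,\ ]=q^{-1}\det$. Each $z\in\mathcal U$ lies in exactly one of them and is unimodular there. Two vectors $z,y\in\mathcal U$ lie in the same one if and only if $q\mid\det(z,y)$. In that case $\omega(z,y)$ computed in $\Lambda$ is the reduction of $\omega(z,y)$ computed in $\OO^2$. For $Y\ge2$, call $\Lambda$ \emph{$Y$-round} if it has no non-zero vector shorter than $|q|^{1/2}/Y$.

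\begin{lemma}\label{round}
All but $O(\Nm q/Y^4)$ lattices of level $q$ are $Y$-round. A $Y$-round $\Lambda$ has a $\mathbb Z$-basis of length $O(Y^3|q|^{1/2})$. If moreover $\Nm(qe)\gg N/Y$, then at most $Y^{O(1)}$ pairs $y,y'\in\Lambda^*$ of length $O(N^{1/4})$ have $[y,y']=e$ and a given value of $\omega(y',y)$.
\end{lemma}
\begin{proof}
A vector whose coordinates have greatest common divisor $\fr e$ with $q$ lies in $O(\Nm\fr e)$ lattices of level $q$. There are $O(\rho^4/\Nm\fr e^2)$ such non-zero vectors of length at most $\rho$. Summing over $\fr e\mid q$ gives the first claim, and Minkowski's second theorem gives the next. Any two pairs as in the last claim differ by some $\gamma\in\SL(\Lambda)$ with $\|\gamma\|\ll N^{1/2}/|qe|\ll Y$. The images under $\gamma$ of the short basis have $Y^{O(1)}$ possibilities.
\end{proof}

For a sequence $\beta$ put $V_\beta(q)=\iota(q)\sum_\Lambda|\sum_{z\in\Lambda}\beta_z|^2$, summed over the lattices of level $q$.

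\begin{lemma}\label{variance}
Let $\beta$ have size $N$, and let $c$ range over a product of some of the $\mathcal L_j$, with $N/\Nm c^3\gg X^\varepsilon$. Then $\E_cV_\beta(c^3)=|\sum\beta_z|^2+O_A(N^2Z^{-A})$.
\end{lemma}
\begin{proof}
We add the primes one at a time. Let $q$ be the cube of the product of those already added, and let $\lambda\in\mathcal L_j$. Put $P=Z^{n_j}$ and $J'=N/\Nm q\ge P^{100}$. By Pythagoras,
\[ V_\beta(q\lambda^3)-V_\beta(q)=\iota(q)\sum_\Lambda D_{\Lambda,\lambda},\qquad D_{\Lambda,\lambda}=\Big|\sum_{z\in\Lambda}\beta_zg_{\Lambda,\lambda}(z)\Big|^2, \]
for suitable functions $g_{\Lambda,\lambda}$ on $\mathbb P^1(\OO/\lambda^3)$ of mean $0$ and mean square $1$. Extend them by zero to vectors divisible by $\lambda$.

If $\Lambda$ is $P$-round, its points in a ball of radius $\asymp N^{1/4}$ are equidistributed modulo $(\lambda\lambda')^3$ with relative error $O(P^6J'^{-1/4})$. On this ball the inner product of $g_{\Lambda,\lambda}$ and $g_{\Lambda,\lambda'}$ is therefore $O(J')$ if $\lambda=\lambda'$, and $O(J'/P)$ otherwise. By duality, $\sum_\lambda D_{\Lambda,\lambda}\ll J'^2$. For the other $\Lambda$, Lemma \ref{count} gives $D_{\Lambda,\lambda}\ll P^3J'^2$. Hence $\E_\lambda V_\beta(q\lambda^3)-V_\beta(q)\ll N^2/|\mathcal L_j|$.
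\end{proof}

\section{Number theoretic lemmas}

\subsection{On character sums}

\begin{lemma}\label{moment}
Let $0<\Nm e\ll X$ and $|v_\lambda|\le1$. Let $p(\chi)\ge0$ be weights on the characters modulo $e$ with $\sum p(\chi)\ll1$. Then
\[ \sum_\chi p(\chi)\,\big|\E_{\lambda\in\mathcal L_1}v_\lambda\chi(\lambda)^3\big|^2\lessapprox\tau(e)^2(\max p)^\kappa . \]
\end{lemma}
\begin{proof}
Fix an integer $j\ge24/\eta$, so that $Z^{jn_1}\ge X$. A product of $j$ primes from $\mathcal L_1$ lies in a given class modulo $e$ with probability $\lessapprox1/\Nm e$. The map $\chi\mapsto\chi^3$ has fibres of size $O(\tau(e)^2)$. So orthogonality gives $\sum_\chi|\E_\lambda v_\lambda\chi(\lambda)^3|^{2j}\lessapprox\tau(e)^2$. H\"older's inequality gives the claim with $\kappa=1/j$.
\end{proof}

\subsection{On cubic characters}
Let $F'=F$, or let $F'=K$ with $d=3$. Fix a finite set $\Sigma\ni3$ of rational primes. We write $(\beta/\alpha)$ for the cubic residue symbol of $F'$, with the primes above $\Sigma$ removed from $\alpha$. By cubic reciprocity, $(\beta/\alpha)$ is a constant multiple of $(\alpha/\beta)$ once the classes of $\alpha$ and $\beta$ modulo cubes are fixed in the completions above $\Sigma$. There are finitely many such classes. The following estimate is standard; compare \cite[\S21]{FI1}.

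\begin{lemma}\label{double}
Let $1\le U,V\ll X$. Let $\alpha,\beta$ run over non-zero integers of $F'$ in balls about $0$ of volumes $O(U)$ and $O(V)$. For bounded coefficients,
\[ \sum u_\alpha u'_\beta(\beta/\alpha)\lessapprox UV\min(U,V)^{-1/24}. \]
If $F'=F$, we may also require $\alpha^\sigma$ and $\beta$ to be coprime outside $\Sigma$.
\end{lemma}
\begin{proof}
By reciprocity we may assume $U\le V$. The inequalities of H\"older and Cauchy bound the $24$th power of the sum by
\[ \lessapprox U^{22}V^{12}\sum_{\alpha,\alpha'}\Big|\sum_\gamma(\gamma/\alpha\alpha'^2)\Big|, \]
where $\gamma$ runs over a ball of volume $\asymp V^{12}$. For $\lessapprox U$ pairs the ideal $(\alpha\alpha'^2)$ is a cube outside $\Sigma$. For the other pairs the summand has period $O(U^2)$ and mean zero, so the inner sum is $O(U^2V^9)$. The coprimality condition only multiplies the summand by a principal character.
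\end{proof}

If $d\ne3$, call a character $\chi$ modulo $a$ \emph{$T$-minor} when $\cond\chi>T$. If $d=3$, call it $T$-minor when $\cond(\chi\cdot(\cdot/a)^{j})>T$ for $j=0,1,2$, the symbol being that of $K$ with $\Sigma=\{3\}$.

\begin{lemma}\label{cubic}
Fix $e\ne0$ and $J\le X$. For each $a$ in a set of non-zero elements of norm $O(J)$, let $\chi_a$ be a $T$-minor cubic character modulo $a$ of conductor prime to $e$. Regard it as a character modulo the part of $a$ prime to $e$. For bounded coefficients,
\[ \sum_{a,b}u_au'_b\chi_a(b)\overline{\chi_b(a)}\lessapprox J^2T^{-\kappa}. \]
\end{lemma}
\begin{proof}
Suppose first that $d\ne3$. Choose integral ideals $\fr C$ representing the class group of $F$, and let $\Sigma$ contain $2$, $3$ and the primes below these ideals. The components of $\chi_a$ above $\Sigma$ have $O(1)$ possibilities, so we may fix them and absorb them into the coefficients. What remains has square-free conductor $\fr A\fr A^\sigma$, and is the restriction of $(\cdot/\fr A)$ for an ideal $\fr A$ of $F$.

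Write $\fr A\fr C=(\alpha)$, where the conjugates of $\alpha$ have comparable size. Then $a=\mu\alpha\alpha^\sigma$, where $\mu\in K$ has bounded denominator and $J/\Nm\mu\gg T$. Similarly write $b=\mu'\beta\beta^\sigma$. Fix $\mu,\mu'$, the two ideals $\fr C$, and the local classes of $\alpha,\beta$. Up to functions of one variable, the summand is
\[ (\beta/\alpha)\overline{(\alpha/\beta)}\cdot(\beta^\sigma/\alpha)\overline{(\alpha^\sigma/\beta)}. \]
The first product is a constant times the indicator of coprimality outside $\Sigma$. Since $\sigma$ inverts $\zeta_3$, we have $\overline{(\alpha^\sigma/\beta)}=(\alpha/\beta^\sigma)$. So the second product is a constant times $\overline{(\beta^\sigma/\alpha)}$. Apply Lemma \ref{double} and sum over $\mu,\mu'$.

Now let $d=3$. Discard those $a,b$ whose powerful part has norm exceeding $T^{1/2}$. Write $a=\mu a_0a_1a_2$, where $a_i$ is the product of the primary primes $\pi\,\|\,a$, $\pi\nmid3$, at which the component of $\chi_a$ is $(\cdot/\pi)^i$. As $\chi_a$ is $T$-minor, at least two of the $a_i$ have norm $\gg T^{1/4}$. The same holds for $b$. After a dyadic subdivision we can therefore choose $i\ne j$ with $a_i$ and $b_j$ both this large. Fix all the other factors, and the components of the characters at $\mu$ and $\mu'$. Up to functions of one variable the summand is $(b_j/a_i)^{i-j}$, and Lemma \ref{double} applies again.
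\end{proof}

When $d=3$, put $[z]=(z_2/z_1)$ for $z=(z_1,z_2)\equiv(1,0)\pmod 9$. This vanishes unless $z\in\mathcal U$. For non-proportional $z,y\in\mathcal U$ in this class,
\begin{equation}\label{kubota}
\big(\omega(z,y)/\det(z,y)\big)=[z]\overline{[y]}.
\end{equation}
Indeed, $z$ and $y$ are the first columns of matrices $\gamma_z,\gamma_y\equiv1\pmod9$ in $\SL(2,\OO)$. By Kubota's theorem \cite{Ku}, the symbol of the first column is a homomorphism on such matrices. The first column of $\gamma_y^{-1}\gamma_z$ is $(\omega,-\det(z,y))$, where $\omega\equiv1\pmod 9$ represents $\omega(z,y)$. Cubic reciprocity and its supplements now give \eqref{kubota}.

\section{The determinant equation I: Triangles}

A \emph{kernel} is a family $H$ of functions $H_a$ on $(\OO/a)^\times$, indexed by $0<\Nm a\ll J$. For sequences $\beta,\beta'$ of size $N$ put
\begin{equation}\label{trivial}
B_q(H)=\sum_a\ \sum_{\det(z,y)=qa}\beta_z\beta'_yH_a(\omega(z,y)),\qquad\text{so that}\qquad B_q(H)\ll N\sum_a\|H_a\|_\infty .
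\end{equation}
In this section $\lambda$ ranges over $\mathcal L_1$, $P=Z^{n_1}$, and $q$ is the cube of a product of primes from distinct $\mathcal L_j$ with $j>1$. We assume that $N\le X$, $J\ge X^\varepsilon$ and $N/\Nm q\asymp J':=JP^3$.

\begin{proposition}\label{key}
Let $|H_a|\le1$ and $1\le T\le Z^{O(1)}$. Assume that either
\begin{enumerate}
\item[(i)] $|\hat H_a(\chi)|\le1/T$ for all $a$ and $\chi$, or
\item[(ii)] every non-zero $H_a$ is a multiple of a $T$-minor cubic character $\chi_a$.
\end{enumerate}
Then $\E_\lambda|B_{q\lambda^3}(H)|\lessapprox NJT^{-\kappa}$.
\end{proposition}

\begin{proof}
Let $Y$ be a small power of $T$, chosen at the end. At a cost $\lessapprox NJ/Y$, we set $H_a=0$ when $\tau(a)>Y$, and discard the lattices of level $q$ that are not $Y$-round. Replace the absolute values by coefficients $v_\lambda$, and let $B_\Lambda$ be the contribution of one remaining lattice. It suffices to show that $B_\Lambda\lessapprox J'JT^{-\kappa}$.

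\medskip\noindent\textbf{Step 1: Cauchy's inequality.}
Let $\Phi\geq0$ be a smooth majorant of the support of $\beta$, supported where $|z|\asymp N^{1/4}$. By Lemma \ref{count},
\begin{equation}\label{triple}
|B_\Lambda|^2\ll J'\,\E_{\lambda_1,\lambda_2}v_{\lambda_1}\bar v_{\lambda_2}\sum_{z,y,y'\in\Lambda^*}\Phi(z)\beta'_y\bar\beta'_{y'}H_a(\omega(z,y))\overline{H_b(\omega(z,y'))},
\end{equation}
where $[z,y]=\lambda_1^3a$ and $[z,y']=\lambda_2^3b$. Put $e=[y,y']$, so that $\Nm e\ll J'$.

If $\lambda_1\mid e$ then $\lambda_1\mid\lambda_2b$, and symmetrically for $\lambda_2$. Counting by $z,a,b$, such terms contribute $\lessapprox J'J^2/P$ to the average. We discard them. This removes in particular the terms with $e=0$ or $\lambda_1=\lambda_2$.

Call $e$ \emph{good} if $\Nm e\ge J'/Y$, $\tau(e)\le Y$, and the powerful part of $e$ has norm at most $Y^2$. There are $\lessapprox J'^2/Y$ pairs $y,y'$ for which $e$ is not good. For each pair, $z$ lies in a sublattice of index $\asymp P^6$, so it has $O(J'/P^6)=O(J^2/J')$ values. We discard these terms too, at a cost $\lessapprox J'J^2/Y$.

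\medskip\noindent\textbf{Step 2: Parametrizing the triangles.}
Fix $y,y'$ and write $y'=x_0y+ev$ with $[y,v]=1$. Thus $x_0$ represents $\omega(y',y)$. The vector $z$ with $[z,y]=A$ and $[z,y']=B$ is
\[ z=\frac{By-Ay'}e=\frac{B-Ax_0}e\,y-Av . \]
It lies in $\Lambda^*$ if and only if $(B-Ax_0)/e$ is an integer prime to $A$, and then this integer represents $\omega(z,y)$. Symmetrically, $\omega(z,y')=(Bx_0^{-1}-A)/e$, the inverse being taken modulo $e$.

Let $\Omega_e$ be the set of triples $(a,b,x)$ with $0<\Nm a,\Nm b\ll J$ and $x\in(\OO/e)^\times$, for which $m=(b-ax)/e$ is an integer prime to $a$. Put $m'=(bx^{-1}-a)/e$. The classes $m\bmod a$ and $m'\bmod b$ are well defined. We need two counts.
\begin{enumerate}
\item[(a)] Each $x$ occurs in $O(J^2/\Nm e)$ triples, by Lemma \ref{count} applied to the vector $(a,m)$.
\item[(b)] Each pair $(a,m\bmod a)$ occurs in $O(J/\Nm a)$ triples, because $b\equiv em\pmod a$ and $x=(b-em)/a$. So each $a$, and likewise each $b$, occurs in $O(J)$ triples.
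\end{enumerate}

Now take $A=\lambda_1^3a$, $B=\lambda_2^3b$ and $x\equiv x_0\lambda_1^3\lambda_2^{-3}\pmod e$. Then $e\mid B-Ax_0$ if and only if $e\mid b-ax$, and in that case
\[ (B-Ax_0)/e\equiv\lambda_2^3m\pmod a,\qquad(Bx_0^{-1}-A)/e\equiv\lambda_1^3m'\pmod b. \]
So $z\in\Lambda^*$ exactly when $(a,b,x)\in\Omega_e$, $\lambda_2\nmid a$ and $\lambda_1\nmid\lambda_2b$.

Since $e$ is good, we can separate the variables $a,b,\lambda_1,\lambda_2$ in $\Phi(z)$ at a cost $Y^{O(1)}$, uniformly in $y,y'$. The sum over $z,\lambda_1,\lambda_2$ then takes the form $(J^2/\Nm e)\Psi_e(x_0)$, where
\[ \Psi_e(x_0)=\frac{\Nm e}{J^2}\,\E_{\lambda_1,\lambda_2}v'_{\lambda_1}v''_{\lambda_2}\sum_{\substack{(a,b,x)\in\Omega_e\\ x\lambda_2^3\equiv x_0\lambda_1^3\ (e)}}u_au'_bH_a(\lambda_2^3m)\overline{H_b(\lambda_1^3m')}. \]
All coefficients are bounded by $1$. Here and below, terms with $\lambda_i\mid e$ are omitted. We have added the terms with $\lambda_1\mid\lambda_2b$, which contribute $\lessapprox1/P$ to $\E|\Psi_e|$. By (a), $\Psi_e\ll1$. Summing over $y,y'$ with Lemma \ref{round} gives
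\begin{equation}\label{reduce}
|B_\Lambda|^2\lessapprox(J'J)^2\Big(Y^{-1}+Y^{O(1)}\big(P^{-1}+\sup\|\Psi_e\|_2\big)\Big),
\end{equation}
the supremum being over good $e$ and all choices of coefficients.

\medskip\noindent\textbf{Step 3: Reduction to one Fourier coefficient.}
Write $\Psi=\Psi_e$. In $\E\,\Psi\bar\Psi$, insert the definition of one factor. For a fixed triple in $\Omega_e$, the weight is a function of $\lambda_1$ times a function of $\lambda_2$. So (a) and repeated use of Cauchy's inequality give
\[ \|\Psi\|_2^8\ll\E_{\lambda_1,\lambda_1'}\E_x\big|\E_{\lambda_2}G(x\lambda_2^3)\big|^2,\qquad G(x)=\Psi(x/\lambda_1^3)\overline{\Psi(x/\lambda_1'^3)}. \]
Put $\nu(\chi)=\E_\lambda\chi(\lambda)^3$ and $p(\chi)=\E_{\lambda_1,\lambda'_1}|\hat G(\chi)|^2$. The right side is $\sum p(\chi)|\nu(\chi)|^2$, and $\sum p(\chi)\ll1$. Expanding $\Psi$ in characters gives
\[ p(\chi)\le\sum_{\psi,\psi'}p_\chi(\psi)p_\chi(\psi')|\nu(\psi\bar\psi')|^2,\qquad p_\chi(\psi)=|\hat\Psi(\chi\psi)\hat\Psi(\psi)|, \]
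and $\sum_\psi p_\chi(\psi)\ll1$. Two applications of Lemma \ref{moment} now give
\begin{equation}\label{inverse}
\|\Psi\|_2\lessapprox Y^{O(1)}\max_\chi|\hat\Psi(\chi)|^\kappa .
\end{equation}

\medskip\noindent\textbf{Step 4: The Fourier coefficients.}
Absorbing $\chi(\lambda_1^3/\lambda_2^3)$ into $v'$ and $v''$, we have
\[ \hat\Psi(\chi)\lessapprox J^{-2}\Big|\sum_{\Omega_e}u_au'_b\,\bar\chi(x)\ \E_\lambda v''_\lambda H_a(\lambda^3m)\ \E_\lambda v'_\lambda\overline{H_b(\lambda^3m')}\Big| . \]
In case (i), by (b) and Lemma \ref{moment}, this is
\[ \ll J^{-1}\sum_a\Big(\sum_{\psi\bmod a}|\hat H_a(\psi)|^2\,|\E_\lambda v''_\lambda\psi(\lambda)^3|^2\Big)^{1/2}\lessapprox YT^{-\kappa}. \]

In case (ii), the averages over $\lambda$ can be absorbed into $u_a,u'_b$, leaving the summand $u_au'_b\bar\chi(x)\chi_a(m)\overline{\chi_b(m')}$. Let $\fr a,\fr b$ be the parts of $a,b$ supported on the primes of $e$, and let $T_1\ge2$. We have
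\[ \sum_{\fr a\mid e^\infty,\ \Nm\fr a>T_1^2}\frac1{\Nm\fr a}\le\frac1{T_1}\prod_{\fr p\mid e}(1-\Nm\fr p^{-1/2})^{-1}\ll\frac Y{T_1}. \]
By (b), we may therefore assume $\Nm\fr a,\Nm\fr b\le T_1^2$ at a cost $\lessapprox Y/T_1$. The part $\fr e$ of $e$ supported on the primes of $\fr{ab}$ then has norm at most $T_1^4Y^2$.

Fix $\fr a,\fr b$, the components of $\chi_a,\chi_b$ at these ideals, the classes of $a,b$ modulo $\fr{abe}$, and $x$ modulo $\fr e$. There are $(T_1Y)^{O(1)}$ choices, and they determine $m\bmod\fr a$ and $m'\bmod\fr b$. At the remaining primes,
\[ x\equiv b/a\pmod{e\fr e^{-1}},\qquad m\equiv b/e\pmod{a\fr a^{-1}},\qquad m'\equiv-a/e\pmod{b\fr b^{-1}}. \]
The sum is thus of the type in Lemma \ref{cubic}, with characters that are $T/T_1^2$-minor. Taking $T_1$ to be a small power of $T$, we obtain $\hat\Psi(\chi)\lessapprox Y^{O(1)}T^{-\kappa}$ in this case as well.

None of the exponents depends on $Y$. So \eqref{reduce} and \eqref{inverse} prove the proposition when $Y$ is a sufficiently small power of $T$.
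\end{proof}

\section{The determinant equation II: The bilinear estimate}

We say that a sequence $\beta$ of size $N$ \emph{oscillates} if, for every $A$,
\begin{equation}\label{osc}
\sum_{z\equiv z_0\ (\fr r)}\beta_z\,g(z/N^{1/4})\ll_ANZ^{-A}
\end{equation}
for all $z_0$, all $\fr r$ of norm at most $Z^A$, and all additive characters $g$ of $\mathbb C^2$ of frequency at most $Z^A$. When $d=3$ we also require that $\beta$ be supported on $z\equiv(1,0)\pmod{18}$, and that \eqref{osc} hold for $\beta_z[z]$ and $\beta_z\overline{[z]}$.

\begin{theorem}\label{typeII}
Let $MN=X$ with $X^{1/3+\varepsilon}\le N\le X^{1/2-\varepsilon}$. If $\alpha$ has size $M$, and $\beta$ has size $N$ and oscillates, then
\[ S=\sum_{s\in\mathcal S}\ \sum_{\det(w,z)=s^3}\alpha_w\beta_z\lessapprox X^{2/3}Z^{-1/2}. \]
\end{theorem}

\begin{proof}
Let $L$ be the power of $Z$ with $Z\le LN/X^{1/2}<Z^2$. By the choice of the $n_j$, we can divide the sets $\mathcal L_j$ into two groups so that $s=c\ell$ with $\Nm\ell\asymp L$, and with $\mathcal L_1$ contributing to $c$. Put $C=X^{1/6}/L$ and $J=N/C^3$. Then
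\[ L\ge X^\varepsilon,\qquad J=L^3(N/M)^{1/2},\qquad ZL^2\le J\le Z^2L^2 . \]
With a smooth majorant $\Phi$ of the support of $\alpha$, Cauchy's inequality gives $|S|^2\ll CM\sum_cD_c$, where
\[ D_c=\sum_{\Lambda\text{ of level }c^3}\ \sum_{w\in\Lambda^*}\Phi(w)\Big|\sum_\ell\ \sum_{z\in\Lambda,\ [w,z]=\ell^3}\beta_z\Big|^2 . \]
It suffices to show that $\E_cD_c\lessapprox NL^2/Z$. Open the square, with $[w,z]=\ell_1^3$, $[w,y]=\ell_2^3$ and $[z,y]=a$. Then $\Nm a\ll J$ and
\begin{equation}\label{plucker}
aw=\ell_2^3z-\ell_1^3y .
\end{equation}

\medskip\noindent\textbf{Step 1: Degenerate terms.}
If $a=0$ then $\ell_1=\ell_2$ and $z=y$. There are $O(NL(M/N)^{1/2})=O(NL^2/Z)$ such terms.

Fix $z,y$ with $a\ne0$, and consider coprime $\ell_1,\ell_2$. By \eqref{plucker}, $w\in\Lambda^*$ if and only if $\ell_1^3\equiv\omega(z,y)\ell_2^3\pmod a$. This places $(\ell_1,\ell_2)$ in one of $O(\tau(a)^2)$ lattices of index $\Nm a$. The bound $|w|\ll M^{1/4}$ places $\ell_1/\ell_2$ in one of $O(1)$ discs of radius $O(|a|J^{-1/2})$. So $(\ell_1,\ell_2)$ lies in one of $O(1)$ convex bodies of volume $O(L^2\Nm a/J)$. By Lemma \ref{count}, there are
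\[ O\big(\tau(a)^2(1+L^2/J)\big) \]
such pairs. Hence the coprime terms with $\Nm a\le2J/Z^4$ number $\lessapprox NJ/Z^4$, and we may insert a smooth cutoff supported on $\Nm a\ge J/Z^4$.

If $\gcd(\ell_1,\ell_2)=g\ne1$ then $g^3\mid a$. The same count applies with $a/g^3$, $L/\Nm g$ and $J/\Nm g^3$ in place of $a$, $L$ and $J$, and gives $\lessapprox NJ/\Nm g^2$ terms. Since $\sum_{g\ne1}\Nm g^{-2}$ is negligible, we may assume $\gcd(\ell_1,\ell_2)=1$.

The product of $\Phi(w)$, the cutoff and $J/\Nm a$ is a smooth function of $z,y,\ell_1,\ell_2,c$. We separate these variables at a cost $Z^{O(1)}$. It remains to prove, for every $A$, that
\begin{equation}\label{goal}
\E_c|B_{c^3}(H)|\ll_ANJZ^{-A},\qquad H_a(x)=\frac{\Nm a}J\sum_{\substack{\gcd(\ell_1,\ell_2)=1\\ \ell_1^3\equiv x\ell_2^3\ (a)}}v_{\ell_1}v'_{\ell_2},
\end{equation}
where $|v|,|v'|\le1$. Lemma \ref{count} gives $H_a\ll\tau(a)^2$. So \eqref{trivial} disposes of the high frequencies in the separation, and we may assume that both sequences in $B_{c^3}$ oscillate.

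\medskip\noindent\textbf{Step 2: Characters whose cube has large conductor.}
For a primitive character $\psi$ put $V(\psi)=J^{-1}\sum_{\ell_1,\ell_2}v_{\ell_1}v'_{\ell_2}\bar\psi(\ell_1)\psi(\ell_2)$, and give the same value to the characters that $\psi$ induces. Only a negligible proportion of the pairs $\ell_1,\ell_2$ share a factor with each other or with $a$. Hence $\hat H_a(\chi)=V(\chi^3)\Nm a/\varphi(a)$, up to a negligible error.

Let $R$ be a large fixed power of $Z$, and put
\[ H_a^\sharp=\frac{\Nm a}{\varphi(a)}\sum_{\chi\bmod a,\ \cond\chi^3\le R}V(\chi^3)\chi . \]
By \eqref{LS}, $\sum_{\cond\psi\le R}|V(\psi)|\ll1$, and so $H_a^\sharp\lessapprox\tau(a)^2$. Apply \eqref{LS} also to the fourth power of the sum over $\ell_1$. It shows that $\lessapprox R^{1/2}Z^4$ primitive $\psi$ of conductor $O(J)$ have $|V(\psi)|>R^{-1/16}$. Those with $\cond\psi>R$ affect $\lessapprox JZ^4R^{-1/2}$ values of $a$.

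In the kernel $H-H^\sharp$, use \eqref{trivial} to discard these $a$, together with those having $\tau(a)>Z$. What remains is $\lessapprox Z^2$ pointwise, and has Fourier coefficients $\lessapprox R^{-1/16}$. Fix all factors of $c$ except the one in $\mathcal L_1$, and apply Proposition \ref{key}(i). This proves \eqref{goal} for $H-H^\sharp$ once $R$ is large enough.

\medskip\noindent\textbf{Step 3: Minor characters.}
Let $R'$ be a large fixed power of $R$, and consider the $R'$-minor characters in $H^\sharp$. We may again assume $\tau(a)\le Z$. Such a character factors as $\chi'\chi_a$, where $\chi'$ collects its components at the primes at which its cube ramifies. Then $\cond\chi'\ll R$, and $\chi_a$ is cubic and $T$-minor with $T\gg R'/R$. So this part of $H^\sharp$ is a sum of $(RZ)^{O(1)}$ kernels $\gamma_a\chi'\chi_a$, with $\gamma_a\lessapprox1$ and $\chi'$ independent of $a$.

The factor $\chi'(\omega(z,y))$ is a function of $z$ times a function of $y$, as one sees by choosing a representative for each point of the projective line modulo the conductor. We absorb it into the sequences. Proposition \ref{key}(ii) then gives \eqref{goal} for this part once $R'$ is large enough.

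\medskip\noindent\textbf{Step 4: The remaining characters.}
If $d\ne3$, these are induced by $O(R'^2)$ primitive characters $\chi_0$. If $d=3$, they have the form $\chi_0\cdot(\cdot/a)^j$. The exponent $j\bmod 3$ is unique unless $(\cdot/a)$ has conductor at most $R'^2$. That happens for only $O(J^{1/2})$ values of $a$, which we may ignore. Since $c^3$ is a cube, \eqref{kubota} gives $(\omega(z,y)/a)=[z]\overline{[y]}$. We absorb this factor into the sequences, which still satisfy \eqref{osc}.

In either case the coefficient $V(\chi_0^3)$ is independent of $a$. Next write $\Nm a/\varphi(a)=\sum_{\fr e\mid a}\mu^2(\fr e)/\varphi(\fr e)$. By \eqref{trivial}, we can truncate $\Nm\fr e$ at a large fixed power of $R'$. We are left with $Z^{O(1)}$ sums of the form
\[ \sum_{c^3\fr r\,\mid\,\det(z,y)\neq0}\beta_z\beta'_y\chi_0(\omega(z,y)), \]
where $\Nm\fr r\le Z^{O(1)}$ and $\chi_0$ is defined modulo $\fr r$. Note that $\fr r$ is prime to $c$. Fix the classes of $z$ and $y$ modulo $\fr r$, and restore the $O(N)$ terms of determinant zero. The sum is then at most $(V_\beta(c^3)V_{\beta'}(c^3))^{1/2}/\iota(c^3)$, with the sequences restricted to those classes. By Lemma \ref{variance} and \eqref{osc}, its average over $c$ is a negligible multiple of $N^2/C^3=NJ$. This proves \eqref{goal}.
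\end{proof}

\section{Prime values}

Put $\xi=8s^3+3u\theta$, so that $N_{F/K}\xi=f(u,s)$. Call an ideal of $F$ \emph{primitive} if it is prime to $6$ and to its conjugate. For $s\in\mathcal S$ and $u\in1+4\OO$, the ideal $(\xi)$ is primitive if and only if $\gcd(u,s)=1$. Fix a smooth non-zero $\Phi_0\ge0$ supported in the unit disc, and put
\[ \A(\fr n)=\sum_{\substack{s\in\mathcal S,\ u\in1+4\OO\\ \gcd(u,s)=1,\ (\xi)=\fr n}}\Phi_0(u/X^{1/4}),\qquad \mathbf A=\frac{X^{1/2}|\mathcal S|}{\mathrm{covol}(4\OO)}\int\Phi_0\ \gtrapprox X^{2/3}. \]
As $8>3\sqrt3$, both $|\xi|$ and $|\xi^\sigma|$ are $\asymp X^{1/4}$. So $\A$ is bounded, and is supported on primitive ideals of norm $\asymp X$.

\subsection{Linear sums}
We follow the method of Fouvry and Iwaniec \cite{FoI}.

\begin{proposition}\label{typeI}
Summing over primitive $\fr d$,
\[ \sum_{\Nm\fr d\le X^{2/3-\varepsilon}}\Big|\sum_{\fr d\mid\fr n}\A(\fr n)-\frac{\mathbf A}{\Nm\fr d}\Big|\ll\frac{\mathbf A}Z . \]
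\end{proposition}
\begin{proof}
Dropping the condition $\gcd(u,s)=1$ costs $O(\sum_s\sum_{\lambda\mid s}\sum_{\lambda\mid u}\tau(\xi))$. The primes of $s$ contribute $\lessapprox1$ to $\tau(\xi)$. For the rest we use the standard inequality $\tau(\fr n)\ll\sum\tau(\fr e)^{O(1)}$, summed over $\fr e\mid\fr n$ with $\Nm\fr e\le\Nm\fr n^{1/4}$; see \cite[\S4]{HB}. Each such $\fr e$ is primitive, and leaves $O(X^{1/2}/(\Nm\lambda\Nm\fr e))$ values of $u$. The cost is therefore a negligible multiple of $\mathbf A$.

Let $\Nm\fr d\asymp D$. Write $4N_{F/K}\fr d=g\fr c$, with $\fr c$ one of a fixed set of representatives for the class group of $K$, and fix $\fr c$. Choose $\nu\in1+4\OO$ with $\fr d\mid8+3\nu\theta$. The conditions on $u$ are then $u\equiv\nu s^3\pmod{g\fr c}$.

We claim that a disc of radius $D^{-1/2}$ in $\mathbb C/\fr c$ contains $O(1)$ of the points $\nu/g$. Choose each $\nu$ so that $\nu/g$ lies in a fixed lift of the disc. The numbers
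\[ \frac{\nu+8/(3\theta)}g\in\frac1{36}\,\fr c\,(\fr d^\sigma)^{-1} \]
are distinct for distinct $\fr d$, and lie in a ball of radius $O(D^{-1/2})$ in $\mathbb C^2$. A difference of two of them has norm $\gg D^{-2}$, and hence length $\gg D^{-1/2}$. This proves the claim.

Let $\mathrm e$ be an additive character of $\mathbb C$ for which $\OO$ is self-dual. Poisson summation in $u$ gives the main term, and an error
\[ \ll\frac{X^{1/2}}D\Big|\sum_{0\ne t\in\fr c^{-1}}\sum_{s\in\mathcal S}\hat\Phi_0(tX^{1/4}/g)\,\mathrm e(ts^3\nu/g)\Big| . \]
We may restrict to $|t|^2\le DX^{-1/2+o(1)}$. A change of variable in the integral defining $\hat\Phi_0$ separates $g$ from $t$ at bounded cost. The frequencies $ts^3$ have norm at most $DX^{o(1)}$ and multiplicity $X^{o(1)}$. By the claim and the additive large sieve on $\mathbb C/\fr c$, the errors sum to at most
\[ X^{o(1)}\frac{X^{1/2}}D\,D^{1/2}\big(D\cdot DX^{-1/2}X^{1/6}\big)^{1/2}=D^{1/2}X^{1/3+o(1)} .\qedhere \]
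\end{proof}

We sieve $N_{F/K}\fr n$ by the primes $\fr q$ of $K$. A square-free ideal $\fr f$ divides $N_{F/K}\fr n$ if and only if $\fr n$ has a divisor of relative norm $\fr f$, and this divisor is unique. So Proposition \ref{typeI} gives a linear sieve problem of level $X^{2/3-\varepsilon}$. The density is $g(\fr q)=2/\Nm\fr q$ if $\fr q\nmid6$ splits in $F$, and $g(\fr q)=0$ otherwise. Define $\mathfrak S>0$ and $\mathbf M$ by
\[ \prod_{\Nm\fr q<y}(1-g(\fr q))\sim\frac{\mathfrak Se^{-\gamma}}{\log y},\qquad\mathbf M=\frac{\mathfrak S\mathbf A}{\log X}. \]
We use the fundamental lemma and the linear sieve for ideals; see \cite{FI3,Co}.

\subsection{Products of primes}
Put $t(\fr n)=\log\Nm\fr n/\log X$.

\begin{proposition}\label{products}
Let $\phi_1,\dots,\phi_j$ be fixed smooth functions supported in $[\frac1{10},1]$. Suppose, for some $i<j$, that $t_1+\dots+t_i\in[\frac13+2\varepsilon,\frac12-2\varepsilon]$ whenever $\phi_1(t_1)\cdots\phi_i(t_i)\ne0$. Then, summing over primes of $F$,
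\[ \sum\A(\fr p_1\cdots\fr p_j)\prod_l\phi_l(t(\fr p_l))=\mathbf M\Big(\int_{t_1+\dots+t_j=1}\prod_l\frac{\phi_l(t_l)}{t_l}\,dt_1\cdots dt_{j-1}+o(1)\Big). \]
\end{proposition}

\begin{proof}
Write the sum as $\sum\alpha(\fr m)\beta(\fr n)\A(\fr{mn})$, where $\fr n$ collects the first $i$ primes. Call an ideal \emph{rough} if it has no prime factor of norm below $W$. Rough ideals have density $\varrho\sim e^{-\gamma}/\log W$ per unit of norm. Let $\rho$ be the convolution of the functions $\phi_l(t)/t$ for $l\le i$. In the spirit of \cite{HB}, we compare $\beta$ with the model
\[ \beta^\sharp(\fr n)=\frac{\rho(t(\fr n))}{\varrho\log X}\,1_{\fr n\text{ rough}} . \]

\medskip\noindent\textbf{Step 1: The model.}
In the sum with $\beta^\sharp$ we have $\Nm\fr m\ll X^{2/3-2\varepsilon}$ and $\rho(t(\fr n))=\rho(1-t(\fr m))+o(1)$. By Proposition \ref{typeI} and the fundamental lemma with level $X^{\varepsilon/2}$, the sum equals
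\[ \mathbf M\Big(\sum_{\fr m\text{ primitive}}\frac{\alpha(\fr m)\rho(1-t(\fr m))}{\Nm\fr m}+o(1)\Big). \]
By the prime ideal theorem this is the stated main term. It remains to show that $\beta^\flat=\beta-\beta^\sharp$ contributes $O(X^{2/3}Z^{-1/3})$.

\medskip\noindent\textbf{Step 2: Passage to vectors.}
Let $\fr C$ run over integral representatives for the class group of $F$, and let $\Sigma$ be the set of primes dividing $6\prod\Nm\fr C$. When $d=3$, the field $F=\mathbb Q(\zeta_{12})$ has class number one, and we take $\fr C=\OO_F$. Choose $\Phi\in C_c^\infty((\mathbb C^\times)^2)$ such that $\sum\Phi(\epsilon z/N^{1/4})=1$, summed over the units $\epsilon$ of $F$ and the powers $N$ of $2$. Write $\fr n=z\fr C^{-1}$ with weight $\Phi(z/N^{1/4})$, and put $w=-\theta(\xi/z)^\sigma$. Then $w$ determines $\fr m$, $|w|\asymp(X/N)^{1/4}$, and
\[ \langle w,z\rangle:=\frac{w^\sigma z-wz^\sigma}{16\theta}=\frac{\xi+\xi^\sigma}{16}=s^3 . \]
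The form $\langle\ ,\ \rangle$ is alternating and $K$-valued, and it is perfect on $\OO_F$ outside $\Sigma$.

Split $w$ and $z$ into classes modulo a fixed high power of $\prod_{p\in\Sigma}p$. The condition $u\in1+4\OO$ says that $\xi\equiv8+3\theta\pmod{12\theta}$, so it depends only on these classes. If a pair of classes contains a solution $(w_0,z_0)$, let $\Lambda_0$ be the $\OO$-lattice that agrees with $\OO_F$ outside $\Sigma$, and is spanned by $w_0,z_0$ at the primes above $\Sigma$. As $s$ is prime to $\Sigma$, only finitely many lattices arise, and the form is perfect on each. So $\Lambda_0$ is free, and we identify it with $\OO^2$ in such a way that $\langle\ ,\ \rangle=\det$. In these classes, $w,z\in\mathcal U$ if and only if $\fr m,\fr n$ are primitive. We can also arrange that $z\equiv(1,0)\pmod{18}$.

We keep $\fr m$ and $\fr n$ primitive but drop the condition $\gcd(u,s)=1$. In the added terms, $\fr n$ has a prime factor above some $\lambda\mid s$. For each $s$ and $\lambda$ there are $O(N/\Nm\lambda)$ such $z$, each with $O(X^{1/2}/N)$ values of $w$. This is acceptable. Finally we separate $w$ and $z$ in $\Phi_0(u/X^{1/4})$, at bounded cost. By Theorem \ref{typeII}, it suffices to show that $\beta^\flat(z\fr C^{-1})\Phi(z/N^{1/4})$, restricted to $\mathcal U$ and to the class of $z$, oscillates.

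\medskip\noindent\textbf{Step 3: Oscillation.}
In \eqref{osc} we may drop the restriction to $\mathcal U$, because $O(NW^{-1/2})$ rough ideals of norm $O(N)$ fail to be primitive. Classes that are not prime to $\fr r$ contain no rough ideals. We expand the class and the smooth weight in Hecke characters of $F$ of analytic conductor $Z^{O(1)}$, at a cost $Z^{O(1)}$.

For a character not of the form $\Nm^{it}$, the sum against $\beta$ is $O(NW^{-1/2})$ by Lemma \ref{scale}. The same bound holds for $\beta^\sharp$, by the fundamental lemma and the convexity bound for Hecke $L$-functions. For the characters $\Nm^{it}$ we use partial summation, since the summatory functions of both $\beta$ and $\beta^\sharp$ equal
\[ \int_1^x\rho\Big(\frac{\log y}{\log X}\Big)\frac{dy}{\log X}+O(xW^{-1/2}). \]
This finishes the proof when $d\ne3$.

\medskip\noindent\textbf{Step 4: The spin.}
Let $d=3$. We need a version of Merikoski's spin estimate \cite{M1} with congruence conditions and weights, and we follow his strategy and that of \cite{FI1}. Let $G(z)$ be the product of $[z]$, $\Phi(z/N^{1/4})$, and the additive character and congruence conditions in \eqref{osc}. The case of $\overline{[z]}$ is the same. Put $G(\fr n)=\sum_{(z)=\fr n}G(z)\ll1$. We claim that
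\begin{equation}\label{spin}
\sum_{\fr d\mid\fr n}G(\fr n)\ll N^{3/4+o(1)}\Nm\fr d^{O(1)},\qquad\sum_{\Nm\fr a,\Nm\fr b\ge U}u_{\fr a}u'_{\fr b}G(\fr{ab})\ll N^{1+o(1)}U^{-1/24}
\end{equation}
for bounded coefficients.

For the first bound, split $z=(z_1,z_2)$ into classes modulo an integer $Q\le Z^{O(1)}\Nm\fr d$, and fix $z_1$. By the P\'olya--Vinogradov inequality for smooth sums, the sum over $z_2$ is $O(N^{1/4+o(1)}Q^{O(1)})$, unless the conductor of $(\cdot/z_1)$ divides $Q$. There are $O(N^{1/6}Q^{O(1)})$ such exceptional $z_1$.

For the second bound, write $z=ab$ with $a,b\in\OO_F$ primitive and with conjugates of comparable size. Fix their dyadic sizes and residue classes, and separate variables. Choose a primitive $b_0$ in the class of $b$ that is prime to every $a^\sigma$ and is not a $K$-multiple of any $b$. If $b$ is prime to $a^\sigma$, put $\omega=\omega(ab,ab_0)$. We have $\det(ab,ab_0)=aa^\sigma\det(b,b_0)$. Also $\omega\equiv1\pmod2$, and away from $6$ we have $b\equiv\omega b_0$ modulo $a^\sigma\det(b,b_0)$. So \eqref{kubota} gives
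\[ [ab]=[ab_0]\,\overline{(b_0/a^\sigma)}\cdot u''_b\cdot(b/a^\sigma), \]
where $|u''_b|=1$ and $u''_b$ depends only on $b$. If $b$ is not prime to $a^\sigma$, both sides vanish. Lemma \ref{double} now gives the second bound.

For $\beta$ with $i\ge2$, the second bound in \eqref{spin} saves a power of $N$. For $i=1$, the two bounds save a power of $N$ by Vaughan's identity, with both parameters a small power of $N$. For $\beta^\sharp$ we use the first bound and the fundamental lemma, with level a small power of $N$. In each case smooth functions of the norm are absorbed into $\Phi$. This completes the proof.
\end{proof}

\subsection{The sieve}\label{sieve}

\begin{proof}[Proof of Theorem \ref{main3}]
Order the primes of $K$ by norm, and write $t=t(\fr q)$ and $t'=t(\fr q')$. In the usual notation, Buchstab's identity gives
\[ S(\A,X^{1/2+\varepsilon})=S_0-S_1+S_2-S_3, \]
where
\begin{align*}
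S_0&=S(\A,X^{1/6}),& S_1&=\sum_{1/6\le t<1/3}S(\A_{\fr q},X^{(2/3-t)/3}),\\
S_2&=\sum_{1/6\le t<1/3}\ \sum_{\substack{\fr q'<\fr q\\ t'\ge(2/3-t)/3}}S(\A_{\fr{qq}'},\fr q'),& S_3&=\sum_{1/3\le t<1/2+\varepsilon}S(\A_{\fr q},\fr q).
\end{align*}
The estimates below hold up to $O(\varepsilon)+o(1)$, with an absolute constant in $O(\varepsilon)$.

The lower and upper functions of the linear sieve are $2e^\gamma\log(y-1)/y$ for $2\le y\le4$ and $2e^\gamma/y$ for $1\le y\le3$. They give
\[ S_0/\mathbf M\ge3\log3,\qquad S_1/\mathbf M\le\int_{1/6}^{1/3}\frac{2\,dt}{t(2/3-t)}=3\log3 . \]

For primitive $\fr n$, the prime factorizations of $\fr n$ and $N_{F/K}\fr n$ correspond. So we may apply Proposition \ref{products}, after approximating regions by sums of products of smooth functions. In $S_2$ we have $1/3\le t+t'\le2/3$. Outside a region of measure $O(\varepsilon)$, either $t+t'$ or $1-t-t'$ therefore lies in the range of that proposition. Summing over the number of prime factors produces Buchstab's function $\mathrm w$, which is at least $1/2$. Thus
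\[ S_2/\mathbf M\ge\int_{1/6}^{1/3}\int_{(2/3-t)/3}^t\mathrm w\Big(\frac{1-t-t'}{t'}\Big)\frac{dt'\,dt}{t'^2\,t}\ge\frac94\log3-\frac32>0.97 . \]

In $S_3$, the terms with $t$ within $3\varepsilon$ of $1/3$ or $1/2$ contribute $O(\varepsilon)\mathbf M$, by the upper bound sieve. The other terms count products of two primes. So
\[ S_3/\mathbf M\le\int_{1/3}^{1/2}\frac{dt}{t(1-t)}=\log2<0.70 . \]

For small $\varepsilon$ we conclude that $S(\A,X^{1/2+\varepsilon})\ge\mathbf M/4$. This sum counts the pairs for which $f(u,s)$ is prime, and each prime ideal arises $O(1)$ times. Only $O(X^{1/2})$ primes of norm $O(X)$ are not degree one primes, while $\mathbf M\gtrapprox X^{2/3}$.
\end{proof}

\section{The Bianchi groups}

\subsection{Elliptic curves}
Let $\mathcal P=(f(u,s))$ be one of the primes in Theorem \ref{main3}. Note that $\mathcal P\nmid6$. Put
\[ E:\quad y^2+y=x^3+ks^2x+\frac{u-1}4 . \]

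\begin{proof}[Proof of Theorem \ref{main2}]
The equation is integral, and its discriminant is $-64ks^6-27u^2=-kf(u,s)$. So $E$ has good reduction outside $\mathcal P$. At $\mathcal P$ the discriminant has valuation one, so the reduction there is multiplicative. Hence $E$ has conductor $\mathcal P$.
\end{proof}

We use the following result of Caraiani and Newton \cite[\S\S6--7]{CN}. Let $E$ be an elliptic curve without complex multiplication over an imaginary quadratic field $K$, and suppose that $E[3]$ is absolutely irreducible over $K(\zeta_3)$. Then $E$ corresponds to a cuspidal automorphic representation of $\mathrm{GL}_2(\mathbb A_K)$ of weight two and trivial central character. (The preprint \cite{OAI} removes the hypothesis on $E[3]$. We do not need this.)

\begin{lemma}\label{modular}
Our curve $E$ corresponds to such a representation $\pi$. It is unramified outside $\mathcal P$, and $\pi_{\mathcal P}$ is an unramified twist of the Steinberg representation.
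\end{lemma}
\begin{proof}
The $3$-division polynomial is $3x^4+6ks^2x^2+3ux-s^4$. At a place $v\mid3$ its roots have valuation $-v(3)/4$, which is not an integer. So it has no root in $K$, and $E[3]$ is irreducible. By the theory of the Tate curve, inertia at $\mathcal P$ acts on $E[3]$ through a group of order $3$. An irreducible subgroup of $\mathrm{GL}_2(\mathbb F_3)$ of order divisible by $3$ contains $\SL_2(\mathbb F_3)$, so the image over $K(\zeta_3)$ is $\SL_2(\mathbb F_3)$. Multiplicative reduction excludes complex multiplication. Hence $\pi$ exists. Its local components are determined by local--global compatibility up to semisimplification \cite{Mok}, since they are generic.
\end{proof}

As $\pi_{\mathcal P}$ is special and $\pi_{\overline{\mathcal P}}$ is unramified, $\pi$ is neither a twist of a base change nor of CM type.

\subsection{Cohomology}

\begin{proof}[Proof of Theorem \ref{main}]
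The cuspidal cohomology of a congruence subgroup, with complex coefficients, is the space of harmonic cuspidal $1$-forms; see \cite[\S1]{FGT}. The new vector of $\pi$ restricts to such a form $\omega_\pi$ on $\mathbb H^3/\Gamma_0(\mathcal P)$. The different of $K$ is principal, so the first Fourier coefficient of the newform occurs in the expansion of $\omega_\pi$ at $\infty$. Thus $\omega_\pi\ne0$.

Let $\Gamma_d'$ be the conjugate of $\Gamma_d$ by $\mathrm{diag}(1,f(u,s))$, so that $\Gamma_d\cap\Gamma_d'=\Gamma_0(\mathcal P)$. The amalgam of $\Gamma_d$ and $\Gamma'_d$ over this subgroup is $\PSL(2,\OO[1/f(u,s)])$ \cite[II.1.4]{Se2}, which has finite abelianization \cite{Se1}. By the Mayer--Vietoris sequence, the cuspidal classes pulled back from $\Gamma_d$ and $\Gamma_d'$ span a space of dimension $2r(\Gamma_d)$.

The traces of $\omega_\pi$ to $\Gamma_d$ and to $\Gamma_d'$ vanish, because $\pi_{\mathcal P}$ has no spherical vector. So $\omega_\pi$ is orthogonal to that space, and $r(\mathcal P)>2r(\Gamma_d)$. The count follows from Theorem \ref{main3}.
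\end{proof}

\subsection{The Picard group}

\begin{proof}[Proof of Corollary \ref{picard}]
Take $d=1$ and $\mathcal P$ as in Theorem \ref{main}, of large norm. A non-zero cuspidal class of $\Gamma_0(\mathcal P)$ pulls back to a non-zero class on $\mathbb H^3/\Gamma_1(\mathcal P)$ that vanishes on the cusps. An integral multiple of it is dual to a closed embedded oriented surface, and some component of this surface is non-separating. By \cite[Theorem 1.2]{JR}, the manifold has no closed embedded totally geodesic surface.
\end{proof}

\end{document}
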